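\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ball}{\mathbb B}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}

\title{Classification of flying wing steady Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge3$, we classify the $O(2)$-symmetric steady gradient Ricci solitons with nonnegative curvature operator whose orbit space has Euclidean volume growth. Up to scaling, the non-flat ones correspond bijectively to finite measures on small spheres in $\Sp^{n-2}$, modulo an action of the Euclidean group. Such a soliton is determined by its asymptotic cone exactly when the cone is the product of a simplicial cone and a Euclidean space. For $n\ge4$, a single cone can carry an infinite-dimensional family of positively curved solitons.
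\end{abstract}

\maketitle

\section{Introduction}

A complete manifold $(M,g)$ is a steady gradient Ricci soliton if $\Ric=\nabla^2f$ for some function $f$. In dimension three, Brendle showed that the Bryant soliton is the only non-flat $\kappa$-noncollapsed example \cite{Br}. Deng and Zhu obtained the same conclusion with linear curvature decay in place of noncollapsing \cite{DZ}, and drew attention to the collapsed solitons with circle symmetry conjectured by Hamilton. These \textit{flying wings} were constructed by Lai, with every cone angle in $(0,\pi)$ \cite{L1}, \cite{L3}. She also proved that a positively curved 3-dimensional steady soliton is either the Bryant soliton, or is $O(2)$-symmetric and asymptotic to a sector \cite[Theorems 1.1, 1.2]{L2}.

In higher dimensions, finite-dimensional families were found by Lavoyer--Peachey \cite{LP} and Chan--Lai--Lee \cite{CLL}. In dimension four, nonnegatively curved steady solitons have recently been classified when they are noncollapsed \cite{De}, \cite{Fa} or K\"ahler \cite{Zh}. For collapsed wings, uniqueness is recorded as open in \cite{CLL} even in dimension three. In this paper we classify them in all dimensions. We write $d=n-1$ and $\Sp=\Sp^{d-1}\subset\R^d$.

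\begin{defi}\label{wing}
A complete connected manifold $(M^n,g)$ is $O(2)$-symmetric if it is obtained from $B^d\times \Sp^1$ by collapsing the circles over $N=\partial B\neq\emptyset$, and
$$g=\bar g+\ph^2d\theta^2,\qquad\theta\in\R/2\pi\mathbb Z,$$
where $\ph$ vanishes exactly on the axis $N$. A flying wing is a non-flat $O(2)$-symmetric steady gradient Ricci soliton with $\Rm\ge0$ for which $(B,\bar g)$ has Euclidean volume growth.
\end{defi}

Let $\mathcal M$ be the set of nonzero finite Borel measures on $\Sp$ whose support lies in an affine hyperplane not containing $0$. We call $\mu$ and $\mu'$ equivalent if $\mu'=Q_*(e^{a\cdot\omega}\mu)$ for some $Q\in O(d)$ and $a\in\R^d$. Our main result is

\begin{theo}\label{main}
Let $n\ge3$. There is a bijection $\mu\mapsto M_\mu$ from the equivalence classes in $\mathcal M$ onto the $n$-dimensional flying wings up to isometry and scaling. It has the following properties.

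(i) $M_\mu$ is diffeomorphic to $\R^n$ and $\ph$ is bounded. When $\sup\ph=2$, there is a $1$-Lipschitz quasi-isometric embedding $M_\mu\to\R^d$ which sends the axis into a bounded neighborhood of the hypersurface
$$\Big\{y\in\R^d\ \Big|\ \int_\Sp e^{\omega\cdot y/2}\,d\mu(\omega)=1\Big\}.$$

(ii) The asymptotic cone of $M_\mu$ is
$$\mathcal C_S=\{y\in\R^d\,|\ \omega\cdot y\le0,\ \forall\,\omega\in S\},\qquad S=\supp\mu.$$

(iii) $M_\mu$ has positive curvature operator if $S$ spans $\R^d$. Otherwise it splits off a line.
\end{theo}

\begin{cor}\label{moduli}
Let $S$ be the support of a measure in $\mathcal M$. Up to scaling, the flying wing with asymptotic cone $\mathcal C_S$ is unique if and only if $S$ is linearly independent. If $S$ consists of $m$ vectors spanning a $k$-dimensional space, the wings with this cone are parametrized by $\R^{m-k}$ modulo a finite group. If $S$ is infinite, as for a round cone with $n\ge4$, they form an infinite-dimensional family.
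\end{cor}

For $n=3$ the set $S$ has at most two points, and Lai's theorems give

\begin{cor}\label{three}
Up to scaling, a non-flat 3-dimensional steady gradient Ricci soliton is a quotient of $\R\times{\rm cigar}$, the Bryant soliton, or the unique flying wing with a given cone angle in $(0,\pi)$.
\end{cor}

The proof is guided by the following picture. The Ricci flow of a wing looks like a circle bundle over a convex domain in $\R^d$. Where the boundary of the domain is nearly flat, it moves inward with speed close to $1+H$, where $H$ is its mean curvature. The Hopf--Cole transformation linearizes this motion and leads to the functions
\begin{align}\label{bmu}
b_\mu(y,t)=t+2\log\int_\Sp e^{\omega\cdot y/2}\,d\mu(\omega).
\end{align}
In Sections 2 and 3 we place wings in a compact class of Ricci flows with caloric coordinates. In Section 4 we prove the speed law as two inequalities. The first produces $\mu$ as the limit of the explicit measures (\ref{mutau}). The second shows that $\mu$ is nonzero and continuous under limits of flows. In Section 5 we prove that $\mu$ determines the flow, by sliding in time and comparing through $1$-Lipschitz maps. In Section 6 we realize every $\mu$.

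Several tools come from earlier work. Functions of the type (\ref{bmu}) were used by Monneau, Roquejoffre and Roussier-Michon to construct travelling graphs for forced mean curvature motion \cite{MRR}; see \cite{HN} for a related use of measures, and \cite{BLT} for convex mean curvature flows in slabs. The preservation of $1$-Lipschitz maps by the harmonic map heat flow goes back to Lee--Tam \cite{LT} and Lee--Wan \cite{LW}. We also use a gradient bound in the spirit of Modica \cite{Mo}, barriers of Fife--McLeod type \cite{FM} and the sliding method \cite{BN}. The first two steps of Section 3 adapt arguments of \cite{L2}.

We point out that for $n\ge4$ the symmetry is a hypothesis of Theorem \ref{main}. The noncollapsed solitons of \cite{L1} and \cite{CLL}, which are also called flying wings, do not satisfy Definition \ref{wing}.

\section{Admissible flows}

We freely use Shi's estimates \cite{Sh}, Hamilton's compactness theorem, and the maximum principle for bounded functions and tensors on flows of bounded geometry. We also need Perelman's theorem (\cite[11.4]{Pe}, \cite[Lemma 6.3.1]{CZ}):

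\smallskip
\noindent(P) \textit{A complete ancient Ricci flow with bounded $\Rm\ge0$ which has Euclidean volume growth at some time is flat.}
\smallskip

Let $g(t)$ be an $O(2)$-symmetric Ricci flow with $\Rm\ge0$, and put $\Box=\partial_t-\Delta$. The double of $B$ is a totally geodesic hypersurface of $M$, and $|\nabla\ph|=1$ on $N$. The plane spanned by $e_\theta=\ph^{-1}\partial_\theta$ and a horizontal unit vector $v$ has curvature $-\bar\nabla^2\ph(v,v)/\ph$. Thus $\ph$ is concave on $B$. By \cite{CG}, so is the depth $D=\dist(\cdot,N)$. When $\ph<2$ we set
$$\ph=2\tanh\frac s2,\qquad w=1-\frac{\ph^2}4,\qquad u=\log w,\qquad q=|\nabla s|^2=\frac{|\nabla\ph|^2}{w^2}.$$
The functions $w,u,q$ are smooth on $M$, $q=1$ on $N$, and $e^{-s}\le w\le4e^{-s}$. On $\R^{n-2}\times{\rm cigar}$ one has $s=D$. The Ricci flow equation gives $\Box\log\ph=0$, hence
\begin{align}\label{basic}
\Box w=qw^2,\qquad\Box u=q,\qquad|\nabla u|^2=(1-w)q,\qquad\Box s=-q\coth s.
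\end{align}
Let $\mathcal L=\Box+2\coth s\,\langle\nabla s,\nabla\,\cdot\,\rangle$. Since $\nabla^2s(e_\theta,e_\theta)=q/\sinh s$, the Bochner formula gives
\begin{align}\label{modica}
\mathcal Lq=-2|\bar\nabla^2s|^2,\qquad\mathcal Ls=q\coth s.
\end{align}
Finally, $R_\theta=\Ric(e_\theta,e_\theta)=-\partial_t\log\ph$ satisfies $\Box R_\theta=-2\langle\Ric,\nabla^2\log\ph\rangle$. So off the axis,
\begin{align}\label{rtheta}
(\Box+2|\nabla\log\ph|^2)R_\theta\ge0\ge(\Box+2|\nabla\log\ph|^2)\frac w{1-w}.
\end{align}

\begin{defi}\label{admissible}
Consider an $O(2)$-symmetric Ricci flow with $\Rm\ge0$ and $\ph<2$, defined for $t\in\R$ or for $t\ge-T$. Let $x(\cdot,t):M\to\R^d$ be an invariant $1$-Lipschitz map with $\Box x=0$, and put $G^{ij}=\langle\nabla x^i,\nabla x^j\rangle$. We call $(M,g(t),x)$ $\Lambda$-admissible if, for some unit vector $e$,

(A1) $\Lambda^{-1}\le|\nabla s|\le1$ and $|\nabla\Rm|\le\Lambda$;

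(A2) $|\Rm|+|\nabla^2x|+|G-I|\le\Lambda e^{-s/\Lambda}$;

(A3) $\langle\nabla s,\nabla(e\cdot x)\rangle\ge\Lambda^{-1}$ wherever $s\ge\Lambda$.
\end{defi}

Unless we say otherwise, $C$ and $c$ are positive constants depending only on $n$ and $\Lambda$.

\begin{lem}\label{geometry}
At each time, a $\Lambda$-admissible flow has the following properties.

(a) $s\le D\le\Lambda s$, $M$ is diffeomorphic to $\R^n$, and ${\rm inj}(M)\ge c$.

(b) $\dist(p,p')\le C|x(p)-x(p')|+C$. For $s_0\ge C$, the map $x$ sends $\{s\ge s_0\}\subset B$ diffeomorphically onto the epigraph of a $C$-Lipschitz function on $e^\perp$, and sends no other point of $B$ into this epigraph.

(c) $x(M)$ contains the ball of radius $D(p)-C$ about $x(p)$. If $z=D(p)-|x(p)-x(p')|\ge0$, then $D(p')\ge z-Ce^{-cz}$.

(d) If $M=L\times L'$ is an $\Sp^1$-invariant isometric splitting and $L$ is not flat, then $\Sp^1$ acts trivially on $L'$, and $L'$ is flat.
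\end{lem}

\begin{proof}
By (A1), $s\le D\le\Lambda s$, and the gradient flow of $s$ identifies $B$ with $\Sigma\times[0,\infty)$ for any level set $\Sigma$. The superlevel sets of $s$ are convex, so $\Sigma$ is connected. Take a large level. By (A2) and (A3), the projection of $x$ to $e^\perp$ is a local diffeomorphism on the complete manifold $\Sigma$, with uniformly bounded inverse differential. It is therefore a covering, hence a diffeomorphism. Above $\Sigma$, the function $s$ increases at a definite rate along the lifts of lines parallel to $e$. This gives the epigraph property. The rest of (a) and (b) follows, since every point lies within bounded distance of this nearly Euclidean region.

For (c), lift a unit speed segment starting at $x(p)$, and use $|D'|\le1+Ce^{-cD}$ along the lift. In (d), the fixed set has codimension two, so $\Sp^1$ acts nontrivially on exactly one factor. Then $s$ is an unbounded function on that factor, and the other factor is flat by (A2).
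\end{proof}

Admissibility is preserved by translations of $(x,t)$. A sequence of $\Lambda$-admissible flows, based at points where $D$ and $x$ are bounded, subconverges to a $\Lambda$-admissible flow. If instead $D\to\infty$ at the base points, the limit is flat.

For a geodesic $\gamma$ in $B$ starting orthogonally from $N$, we put $k(\gamma)=\int_\gamma\Ric_{\bar g}(\gamma',\gamma')\ge0$.

\begin{lem}\label{speed}
On a $\Lambda$-admissible flow, a shortest geodesic $\gamma$ from $N$ to $p$ satisfies
\begin{align}\label{ricint}
\frac{\ph(p)}2+k(\gamma)\le\int_\gamma\Ric(\gamma',\gamma')\le C.
\end{align}
Consequently $-C\le\partial_tD\le-\ph/2$. If $D(p,t)\ge1$ and $\tau\ge0$, then
\begin{align}\label{back}
D(p,t-\tau)\ge D(p,t)+\tau-C,\qquad|x(p,t-\tau)-x(p,t)|\le Ce^{-cD(p,t)}.
\end{align}
\end{lem}

\begin{proof}
The upper bound comes from (A2). We have $\Ric(\gamma',\gamma')=\Ric_{\bar g}(\gamma',\gamma')-\ph''/\ph$, and $q\le1$ gives $1-\ph'\ge\ph^2/4$. Let $\ph|_\gamma$ attain its maximum at $r$. Then
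$$-\int_0^r\frac{\ph''}\ph=\frac{1-\ph'(r)}{\ph(r)}+\int_0^r\frac{(1-\ph')\ph'}{\ph^2}\ge\frac{\ph(r)}4+\frac{\ph(r)}4\ge\frac{\ph(p)}2.$$
This proves (\ref{ricint}). Integrating $\partial_tD$ and $\partial_tx=\Delta x$ gives (\ref{back}).
\end{proof}

\begin{lem}\label{liouville}
Consider an ancient $O(2)$-symmetric flow of bounded geometry with $\ph<2$ and $c\le|\nabla s|\le C$.

(a) If $\Box v\le0$ and $v\le Ce^{-cs}$, then $v\le0$.

(b) If $v$ is bounded, $v\to0$ uniformly at $N$, and $\mathcal Lv\le0$ off $N$, then $v\le0$.
\end{lem}

\begin{proof}
For $0<\alpha<1$, (\ref{basic}) gives
\begin{align}\label{walpha}
\Box w^\alpha\ge\alpha(1-\alpha)qw^\alpha\ge c_\alpha w^\alpha.
\end{align}
In (a) we get $v\le Ce^{-c_\alpha(t-t_0)}w^\alpha$ for small $\alpha$, and we let $t_0\to-\infty$. In (b), we have $\mathcal L(v-\eps s)\le-c\eps$. So $\sup(v-\eps s)$ decreases at a definite rate while it is positive. As it is bounded and the flow is ancient, it is never positive.
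\end{proof}

\begin{rem}\label{xunique}
On an eternal admissible flow, $x$ is unique up to a Euclidean motion. Indeed, by (\ref{back}) and (A2), as $t\to-\infty$ the metrics $\bar g(t)$ increase to a complete flat metric on $B\setminus N$. The maps $x(\cdot,t)$ converge to an isometry from it onto $\R^d$, with error $O(e^{-cs})$ on $\{D\ge1\}$. By Lemma \ref{liouville}(a), this isometry determines $x$.
\end{rem}

\section{Curvature decay of flying wings}

Let $(M,g,f)$ be a flying wing. By averaging, we may assume that $f$ is invariant. Let $X=\nabla f$, let $\Psi_t$ be the flow of $-X$, and let $g(t)=\Psi_t^*g$. In this section the constants depend on the soliton.

\begin{prop}\label{wingadm}
The function $\ph$ is bounded. After scaling so that $\sup\ph=2$, the flow $g(t)$ is admissible, and there is $v\in\R^d$ with
\begin{align}\label{selfsim}
x(\Psi_h(p),t)=x(p,t+h)-hv.
\end{align}
\end{prop}

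\begin{proof}
The curvature is bounded because $R+|X|^2$ is constant. Also $\partial_tR=2\Ric(X,X)\ge0$. By volume comparison in the double of $B$, every $r$-ball in $B$ has volume at least $cr^d$. A geodesic of $B$ ending at $p$ extends beyond $p$ by length $D(p)$. So the concavity of $\ph$ gives
\begin{align}\label{concave}
|\nabla\log\ph|\le\frac1D,\qquad\ph(p')\le\Big(1+\frac{\dist(p,p')}{D(p)}\Big)\ph(p).
\end{align}
Since the curvature is bounded, there is $\delta>0$ such that $|\nabla\ph|\ge\frac12$ and $\ph\ge D/2$ on $\{D\le\delta\}$. With (\ref{concave}), this shows that $\ph\ge c\min(D,1)$, so $M$ has bounded geometry.

\textit{Step 1: $R\le CD^{-2}$.} Otherwise, point picking gives $p_i$ and $r_i\le D(p_i)/2$ with $r_i^2R(p_i)\to\infty$ and $R\le4R(p_i)$ on the $r_i$-ball about $p_i$. The last bound also holds at earlier times. Unroll the circle over these balls and rescale by $R(p_i)$. By (\ref{concave}) and the volume bound, the limit is a non-flat ancient flow with bounded $\Rm\ge0$, whose final slice $B_\infty\times\R$ has Euclidean volume growth. This contradicts (P).

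\textit{Step 2: $\ph$ is bounded.} The asymptotic cone of $B$ is $d$-dimensional, so it has points of volume density one \cite{BGP}. Balls of $B$ centered on $N$ have at most half the Euclidean volume. By volume convergence, there are therefore points tending to infinity with $D\ge c\,\dist(o,\cdot)$, where $o$ is fixed. If $\ph\ge cD$ held everywhere, $M$ would have Euclidean volume growth, contrary to (P). So $\inf\ph/D=0$.

Since $X$ is tangent to $N$, a shortest geodesic $\gamma$ from $N$ satisfies at its endpoint
\begin{align}\label{XD}
\langle X,\gamma'\rangle=\int_\gamma\Ric(\gamma',\gamma')\ge-\int_\gamma\frac{\ph''}\ph\ge\frac{1-\ph/D}{\max_\gamma\ph}.
\end{align}
By (\ref{concave}), $\max_\gamma\ph\le2\ph$. Along a trajectory of $X$ we thus have $D'\ge1/(4\ph)$ as long as $\ph\le D/2$. Moreover $\ph'=R_\theta\ph\le C\ph/D^2$, and so $(1/\ph)'\ge4C(1/D)'$. Start at a point where $\ph/D$ is small. Then $\ph$ at most doubles along the trajectory, while $D$ grows linearly. Since $|X|$ is bounded, (\ref{concave}) bounds $\ph$ everywhere. We normalize $\sup\ph=2$. By (\ref{XD}), $X(D)\ge\frac14$ on $\{D\ge4\}$.

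\textit{Step 3: $R\le Ce^{-cD}$.} Where $D$ is large, balls of any fixed radius in $B$ are nearly Euclidean, and $X$ is nearly parallel on them. Mollifying $D$ at a large fixed scale gives a function $\tilde D$ such that, on a region $\{\tilde D\ge D_1\}$,
$$|\tilde D-D|\le C,\qquad|\nabla\tilde D|\le2,\qquad|\Delta\tilde D|\le10^{-2},\qquad X(\tilde D)\ge\tfrac15.$$
We have $(\Delta+X)R=-2|\Ric|^2\ge-CD^{-2}R$. For $D_1$ large, both $e^{-\tilde D/100}$ and $1+\tilde D^{-1/2}$ are strict supersolutions of $\Delta+X+CD^{-2}$. Since $R\to0$ as $D\to\infty$, the maximum principle for the quotient gives $R\le Ce^{-\tilde D/100}+\eps(1+\tilde D^{-1/2})$ for every $\eps>0$. By interpolation, the derivatives of $\Rm$ also decay exponentially.

\textit{Step 4: (A1).} We first claim that
\begin{align}\label{rthetapos}
R_\theta\ge c(D_1,D_2)>0\quad{\rm on}\ \{D_1\le D\le D_2\},\qquad 0<D_1<D_2.
\end{align}
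If not, $R_\theta$ vanishes at a point off the axis in a limit flow, and hence identically by (\ref{rtheta}). Then $\bar\nabla^2\ph=0$, and $\ph$ is unbounded along normal geodesics. This is a contradiction.

By (\ref{rthetapos}), every trajectory of $X$ off $N$ reaches $\{D\ge4\}$, and $\ph$ strictly increases along it. By Step 3, any two such trajectories remain joined by curves of bounded length on which $D\to\infty$. So by (\ref{concave}), $\ph$ has the same limit along all of them, and this limit must be $2$. Hence $0<w\le Ce^{-cD}$.

Now compare the two functions in (\ref{rtheta}) on $\{\tilde D\ge D_1\}$. We use (\ref{rthetapos}) on the boundary, and add $\eps e^{-\tilde D/100}$ to $R_\theta$ to get a strict supersolution. We obtain $w\le CR_\theta$ on $\{D\ge\delta\}$. Therefore
\begin{align}\label{Xs}
\langle X,\nabla s\rangle=\ph R_\theta/w\ge c\quad{\rm on}\ \{D\ge\delta\},
\end{align}
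and $|\nabla s|\ge c$ everywhere. The gradient estimate for the positive solution $-\log(\ph/2)$ of $(\Delta+X)v=0$ shows that $q$ is bounded. Then (\ref{modica}) and Lemma \ref{liouville}(b) give $q\le1$.

\textit{Step 5: coordinates.} By Step 3 and (\ref{Xs}), $\bar g(t)$ converges as $t\to-\infty$ to a complete flat metric on $B\setminus N$. On $\{s\ge1\}$ the error is $O(e^{-cs})$ with all derivatives. The limit has Euclidean volume growth, so there is an isometry $y$ from it onto $\R^d$. The field $X$ is parallel in the limit. Thus $dy(X)=v$ is constant and $y\circ\Psi_h=y-hv$.

Let $\Pi$ move points along the gradient lines of $s$ from the level $s$ to the level $\chi(s)$. Here $\chi$ is smooth and nondecreasing, $\chi=1$ near $0$, and $\chi(s)=s$ for $s\ge2$. Then $\tilde y=y\circ\Pi$ is smooth on $M\times\R$ with bounded derivatives, and $|\Box\tilde y|\le Cw^\alpha$ for a small $\alpha$. Solve $\Box x=0$ with $x=\tilde y$ at time $t_0$, and let $t_0\to-\infty$. By (\ref{walpha}) we get a solution with $|x-\tilde y|\le Cw^\alpha$. Parabolic estimates give (A2), and (\ref{Xs}) gives (A3) with $e=v/|v|$. Lemma \ref{liouville}(a), applied to $|\nabla(\xi\cdot x)|^2-|\xi|^2$, shows that $x$ is $1$-Lipschitz. The same lemma gives (\ref{selfsim}).
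\end{proof}

\section{The measure at infinity}

Let $(M,g(t),x)$ be $\Lambda$-admissible with $\dist(0,x(M,0))\le A$. Until Lemma \ref{barrier}, the constants may also depend on $A$. For large $\tau$ we put
$$K=K(\tau)=\log^2\tau,\qquad\ell=\tau^{3/4},\qquad\Omega^K_t=x\big(\{D(\cdot,t)\ge K+\log4\}\big).$$
A quantity is \textit{negligible} if it is $O(\tau^{-m})$ for every $m$. We write $\Ball_r$ for the closed $r$-ball about $0$ in $\R^d$. By (\ref{back}), there is a point $o$ with
\begin{align}\label{center}
D(o,-\tau)\ge\tau-C,\qquad|x(o,-\tau)|\le C.
\end{align}
Let $\rho_\tau+K$ be the signed distance to the convex hull of $\Omega^K_{-\tau}\cap\Ball_{3\tau}$, taken negative inside. We define a measure on $\Sp$ by
\begin{align}\label{mutau}
d\mu_\tau=\Big(\frac\tau{4\pi}\Big)^{\frac{d-1}2}e^{\rho_\tau(\tau\omega)/2}\,d\omega.
\end{align}

The function $\rho_\tau$ is convex and $1$-Lipschitz, and $\rho_\tau(0)\le-\tau+C$ by Lemma \ref{geometry}(c). The set $\{D\ge K+\log4\}$ is convex in $B$. By (A2), $x$ maps its geodesics of length $O(\tau)$ to straight segments up to a negligible error. So the convex hull above lies within negligible distance of $\Omega^K_{-\tau}$, and
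\begin{align}\label{hull}
\max(\rho_\tau,-K)=\dist(\cdot,\Omega^K_{-\tau})-K+{\rm negligible}\quad{\rm on}\ \Ball_{\tau+3\ell}.
\end{align}

\begin{lem}\label{radial}
Let $\rho$ be convex and $1$-Lipschitz with $\rho(0)\le-\tau+C$. For $|z|\le2\ell$,
$$e^{(\rho((\tau+z)\omega)-z)/2}=(1+O(\tau^{-1/5}))\,e^{\rho(\tau\omega)/2}+{\rm negligible}.$$
\end{lem}

\begin{proof}
The function $h(r)=C-\tau+r-\rho(r\omega)$ is nonnegative, nondecreasing and concave, so $0\le h'\le h/r$. Thus $h(\tau+z)=(1+O(\tau^{-1/4}))h(\tau)$. This suffices when $h(\tau)\le K$. Otherwise both sides are negligible.
\end{proof}

The next lemma is the lower bound for the speed.

\begin{lem}\label{viscosity}
Fix $K\in[K(\tau),K(2\tau)]$ and let $\varrho(y,t)=\dist(y,\Omega_t^K)-K$. On the set where $\tau<-t<2\tau$, $|y|<|t|+3\ell$ and $\varrho>K^2$, we have in the viscosity sense
$$\partial_t\varrho-\Delta\varrho\ge1-{\rm negligible}.$$
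\end{lem}

\begin{proof}
Put $K_1=K+\log4$, and let $x(p)$ be a point of $\Omega_t^K$ nearest to $y$. Then $D(p,t)=K_1$, and (\ref{center}) gives $\dist(p,o)\le|t|+C\ell$. By concavity, $D$ increases from $p$ toward $o$ at a rate at least $1-C\tau^{-1/4}$. By the first variation formula, any two shortest geodesics from $N$ to $p$ therefore meet at an angle at most $C\tau^{-1/8}$. We construct a smooth function that touches $\varrho$ from above at $(y,t)$, for times $t'\le t$, and satisfies the inequality there.

Suppose first that $k(\gamma)\ge1/(10K)$ for every shortest geodesic $\gamma$. By (\ref{ricint}), $D(p,t')\ge K_1+(1+\frac1{15K})(t-t')$ for $t'\le t$ near $t$. So we may take
$$|y'-x(p,t)|-K-\Big(1+\frac1{20K}\Big)(t-t').$$
Its Laplacian is at most $d/K^2<1/(20K)$.

Now suppose that $k(\gamma)<1/(10K)$ for some shortest geodesic $\gamma$. Consider any normal geodesic of length $K_1$ with $k\le1/(5K)$. The operator $\overline{\Rm}(\cdot,\gamma')\gamma'$ is nonnegative, so it is bounded by its trace. Hence, in a parallel frame, a Jacobi field with $J'(0)=0$ satisfies
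\begin{align}\label{jacobi}
|J(r)-J(0)|\le\tfrac13|J(0)|,\qquad|J'(r)|\le|J(0)|,\qquad0\le r\le K_1.
\end{align}
In particular $p$ is not a focal point of $N$ along $\gamma$.

We claim that $\gamma$ is the only shortest geodesic. By Toponogov's theorem, the foot of another one is joined to that of $\gamma$ by a geodesic of $N$ of length at most $CK\tau^{-1/8}$. Consider the normal geodesics of length $K_1$ issuing from this arc. By (\ref{jacobi}), the bound on $\nabla\Rm$ and continuity, they stay $CK\tau^{-1/8}$-close to $\gamma$ in $C^1$ and have $k\le1/(5K)$. Parallel transports along them agree up to $o(1)$. So in the coordinates $x$, the velocity of the curve of endpoints stays within $\frac12$ of a fixed unit vector. Such a curve cannot close up, which proves the claim.

Thus $D$ is smooth near $(p,t)$. Along $\gamma$, the shape operator $\mathcal A=-\bar\nabla^2D$ satisfies $\mathcal A(0)=0$ and $\mathcal A'=\mathcal A^2+\overline{\Rm}(\cdot,\gamma')\gamma'$. So $\mathcal A\ge0$, and $H=\tr\mathcal A$ satisfies
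$$\Big(\frac H{1+rH}\Big)'=\frac{H'-H^2}{(1+rH)^2}\le\Ric_{\bar g}(\gamma',\gamma').$$
As the touching function we take the distance to a small piece of $\partial\Omega^K_{t'}$ near $x(p)$, minus $K$. We now omit negligible errors. By (\ref{ricint}), its time derivative is at least $1+k(\gamma)$. Let $\kappa_i$ be the eigenvalues of $\mathcal A$ at $p$, and let $r=|y-x(p)|\ge K^2$. By Jensen's inequality, its Laplacian is
$$\sum_i\frac{\kappa_i}{1+r\kappa_i}\le\frac H{1+rH/(d-1)}\le\frac H{1+K_1H}\le k(\gamma).$$
This completes the proof.
\end{proof}

\begin{prop}\label{monotone}
Let $\zeta>0$ be smooth on $\Sp$. For $\tau'\ge\tau\ge C_\zeta$, with $-\tau'$ in the interval of definition,
$$\mu_\tau(\zeta)\ge(1-C_\zeta\tau^{-1/5})\,\mu_{\tau'}(\zeta)-C_\zeta\tau^{-1}.$$
If the flow is eternal, $\mu_\tau$ converges weakly to a measure $\mu$ with $\mu(\Sp)\le C$.
\end{prop}

\begin{proof}
By dyadic iteration we may assume $\tau'\le2\tau$. Let $K'=K(\tau')$, and define $\varrho$ using $K'$. Choose a smooth nondecreasing positive function $\Theta(\varrho)$ which is constant for $\varrho\le K'^2+1$ and equals $e^{\varrho/2}$ for $\varrho\ge K'^2+2$. The touching functions in Lemma \ref{viscosity} have unit gradient, so
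$$(\partial_t-\Delta)\Theta\ge(\tfrac14-{\rm negligible})\,\Theta-Ce^{K'^2/2}.$$
This holds in the viscosity sense, and hence in the sense of distributions. Write $y=r\omega$ and $z=r+t$. We test against
$$\Gamma=r^{-\frac{d-1}2}e^{-z/2}\sigma(z)\zeta(\omega),\qquad\sigma(z)=\frac2\ell\sin^2\Big(\frac{\pi z}\ell\Big)\mathbf 1_{[\ell,2\ell]}(z).$$
Since $\sigma''\ge-4\pi^2\ell^{-2}\sigma$, a direct computation gives
$$(\partial_t+\Delta+\tfrac14)\Gamma=r^{-\frac{d-1}2}e^{-z/2}\big(\sigma''\zeta+O(\tau^{-2})\sigma\big)\ge-C_\zeta\tau^{-3/2}\Gamma.$$
Also $e^{K'^2/2}\Gamma$ is negligible. Hence $I(t)=\int\Theta\Gamma\,dy$ satisfies
$$I(-\tau)\ge(1-C_\zeta\tau^{-1/2})I(-\tau')-{\rm negligible}.$$
By (\ref{hull}) and Lemma \ref{radial}, $I(-\tau')$ equals $(4\pi)^{\frac{d-1}2}(1+O(\tau^{-1/5}))\mu_{\tau'}(\zeta)$ up to a negligible error.

At time $-\tau$ we must replace $K'$ by $K=K(\tau)$. Move from a nearest point of $\Omega^K_{-\tau}$ toward $o$. The depth increases at an average rate at least $1-C\tau^{-1/4}$, and $K'-K\le C\log\tau$. So $\varrho\le\dist(\cdot,\Omega^K_{-\tau})-K+C\tau^{-1/5}$. This bounds $I(-\tau)$ above by the corresponding expression in $\mu_\tau(\zeta)$, and the inequality follows.

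Finally let $\tau'\to\infty$ and then $\tau\to\infty$. We find that $\mu_\tau(\zeta)$ is bounded and that its upper and lower limits agree.
\end{proof}

We call $\mu$ the \textit{measure of the eternal flow}. For a convex $1$-Lipschitz function $b_0$ on $\R^d$, let
$$W^T(\cdot,t)=e^{(t+T)/4}e^{(t+T)\Delta}\big(e^{b_0/2}\big),\qquad t\ge-T.$$

\begin{lem}\label{laplace}
Let the flow be eternal and take $b_0=\rho_T$. As $T\to\infty$, uniformly for $|y|+|t|\le T^{1/4}$,
$$W^T(y,t)=(1+o(1))\int_\Sp e^{(\omega\cdot y+t)/2}d\mu_T+o(1)\,e^{(|y|+t)/2}.$$
In particular $W^T\to e^{b_\mu/2}$. As a function on space-time, $b_\mu$ does not depend on the choice of origin.
\end{lem}

\begin{proof}
Put $T'=T+t$. In the heat kernel integral write $y'=(T+z)\omega$ and $|y'-y|=T'+z'$. Then
$$e^{T'/4}e^{-|y'-y|^2/4T'}=e^{-z'/2}e^{-z'^2/4T'}.$$
Since $\rho_T(y')\le z+C$, the range $|z|>T^{3/4}$ contributes only to the error. In the remaining range, $z'=z-\omega\cdot y-t+o(1)$. The formula follows from Lemma \ref{radial} by integrating in $z$.

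A different origin gives another convex function $\rho'$ on the time slice $-T$, and changes $K$ by $o(1)$. By (\ref{hull}), $\max(\rho',-K)-\max(\rho_T,-K)\to0$ uniformly on $\partial\Ball_{T+T^{3/4}}$. Lemma \ref{radial} applies to both functions, so they give the same limit of $W^T$.
\end{proof}

We turn to the upper bound for the speed. For a general $b_0$ as above, and $t=-\tau\ge-T$, put
\begin{align*}
&W_*=\int_\Sp e^{(\omega\cdot y+t)/2}d\omega,\qquad\hat b=2\log(W^T+\tau^{-1}W_*),\\
&E_t=\{\hat b(\cdot,t)\le-K(\tau)\},\qquad\hat\rho=\dist(\cdot,E_t)-K(\tau).
\end{align*}
Functions on $\R^d$ are regarded as functions on $M$ through $x$. Let $\alpha=1/(2\Lambda)$ and $\gamma=\alpha/4$. From now on, the constants do not depend on $A$.

\begin{lem}\label{barrier}
Let $\tau_0\ge C$ and $0<\eps\le c$. Suppose that
\begin{align}
&\hat b(0,-\tau)\le-\tau+K(\tau)\quad{\rm for}\ \tau_0\le\tau\le T,\label{H1}\\
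&0\in x(M)\quad{\rm and}\quad w<e^{\hat\rho+\eps}+\eps e^{\alpha\hat\rho}\quad{\rm at}\ t=-T.\label{H2}
\end{align}
Then $0\in x(M,-\tau)\setminus x(N,-\tau)$ for $\tau_0\le\tau\le T$. If also $\eps e^{-\gamma(T-\tau)}\le\tau^{-4}$, then
\begin{align}\label{upper}
\rho_\tau(\tau\omega)\le\hat b(\tau\omega,-\tau)+C\sqrt\eps+C\tau^{-1/2}.
\end{align}
\end{lem}

\begin{proof}
Sums of log-convex functions are log-convex. So $\hat b$ is convex and $1$-Lipschitz, and
\begin{align}\label{bhat}
\partial_t\hat b\ge\Delta\hat b+\tfrac12(1+|\nabla\hat b|^2)\ge\Delta\hat b+|\nabla\hat b|.
\end{align}
We have $W_*\ge c(1+|y|)^{-\frac{d-1}2}e^{(|y|-\tau)/2}$. Together with (\ref{H1}), this gives
\begin{align}\label{pinched}
\Ball_{\tau-2K}\subset E_t\subset\Ball_\tau,\qquad\{\hat b\le K\}\subset\Ball_{\tau+2K}.
\end{align}
By convexity, the radial derivative of $\hat b$ is at least $1-4K/\tau$ on $\{|\hat b|\le K\}$. Let $H$ be the mean curvature of $\partial E_t$ at the nearest point, and let $\dot K=dK/dt$. Outside $E_t$, (\ref{bhat}) gives
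$$\partial_t\hat\rho\ge1+H+\dot K\big(|\nabla\hat b|^{-1}-1\big)\ge1+\Delta\hat\rho-\tau^{-3/2}.$$
Define
$$\eta=\eps e^{-\gamma(t+T)}+\tau^{-4},\qquad\sigma_1=10\sqrt{\eta/\gamma},\qquad\sigma=\eps+\int_{-T}^t\big(\sigma_1+|t'|^{-3/2}\big)dt'.$$
Then $\eta'\ge-\gamma\eta$ and $\sigma\le C\sqrt\eps+C\tau^{-1/2}$. Put $\beta=\hat\rho+\sigma$. Since $\hat\rho$ is convex, $G\le I$ and $\Box x=0$, we have $\Box\beta\ge1+\sigma_1$ and $|\nabla\beta|\le1$ wherever $x\notin E_t$. We claim that
\begin{align}\label{wbar}
w<\bar w:=e^\beta+\eta e^{\alpha\beta}\qquad{\rm for}\ \tau_0\le\tau\le T.
\end{align}

This is automatic outside the compact set $\{\beta\le0\}$. So if it fails, there is a first touching point, and $\beta<0$ there. Up to that time, $\beta\ge-1$ on $N$, because $w=1$ on $N$. Hence
\begin{align}\label{Dbeta}
D\ge-\beta-1,\qquad w\le Ce^{2\alpha\beta}.
\end{align}
At the touching point it follows that $\beta\ge-C\log\tau$, so $x\notin E_t$. Write $\bar w=e^\beta(1+r)$, where $r=\eta e^{-(1-\alpha)\beta}$. If $r<\sigma_1/4$, then
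$$\Box\log\bar w\ge(1-r)(1+\sigma_1)-2r>1\ge\Box u.$$
If $r\ge\sigma_1/4$, then $e^\beta(1+r)^2\le\eta(1+r)^2/r<\gamma r$, and so
$$\Box\bar w\ge(\alpha-\alpha^2-\gamma)re^\beta\ge\gamma re^\beta>\bar w^2\ge\Box w.$$
Both are impossible at a first touching point. This proves (\ref{wbar}).

By (\ref{Dbeta}), points with $x\in E_t$ have $D\ge K-2$, so $x$ is a local diffeomorphism of $B$ near them. The image of $(x,t)$ is therefore open and closed in the connected set $\bigcup_tE_t\times\{t\}$. It meets this set by (\ref{H2}). So $E_t\subset x(M,t)\setminus x(N,t)$, which gives the first assertion.

Now let $\eta\le2\tau^{-4}$. On $\{\hat\rho=-\log\tau\}$, (\ref{wbar}) gives $D\ge s\ge\log(4\tau)-\sigma-C/\tau$. A path from $x^{-1}(E_t)$ to $N$ must cross this level, and $x$ is $1$-Lipschitz. Hence $\Omega_t^K$ contains all points of $E_t$ at distance at least $\sigma+C/\tau$ from $\partial E_t$. By (\ref{pinched}), $\rho_\tau(\tau\omega)\le\hat\rho(\tau\omega,t)+2\sigma+C/\tau$. The bound on the radial derivative gives $\hat\rho\le\hat b+CK^2/\tau$ at $\tau\omega$. This proves (\ref{upper}).
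\end{proof}

\begin{lem}\label{initial}
Let the flow be eternal and take $b_0=\rho_T$. There is $\tau_0$, depending only on $n$, $\Lambda$ and an upper bound for $\mu(\Sp)$, such that for each $\eps>0$ the conditions (\ref{H1}) and (\ref{H2}) hold for all large $T$.
\end{lem}

\begin{proof}
For $\tau\le T^{1/4}$, (\ref{H1}) follows from Lemma \ref{laplace}. For $\tau\ge T^{1/4}$ it follows from $W^T\le T^dW_*$. The condition $0\in x(M,-T)$ follows from (\ref{center}).

The set $E_{-T}$ lies within negligible distance of $\Omega^K_{-T}$. So Lemma \ref{geometry}(c) gives, where $\hat\rho\le0$,
\begin{align}\label{Dlow}
D\ge-\hat\rho+\log4-Ce^{c\hat\rho}-o(1).
\end{align}
In particular $w\le Ce^{2\alpha\hat\rho}$. Suppose that (\ref{H2}) fails at points $p_i$ and times $-T_i\to-\infty$. Then $\hat\rho(p_i)$ is bounded, and hence so is $D(p_i)$. Translate $(x(p_i),-T_i)$ to the origin and pass to a limit flow. By (\ref{pinched}), $\hat\rho$ converges to an affine function $\lambda(y)=\omega\cdot y+\lambda(0)$ with $|\omega|=1$. In the limit, $x(M,0)$ contains a half-space $\{\lambda\le-C\}$, the bound (\ref{Dlow}) holds with $\lambda$ in place of $\hat\rho$, and $u\ge\lambda+\eps$ at the base point.

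By (\ref{back}), $x(M,t)$ contains such a half-space for every $t\le0$. So $B$ has asymptotic volume ratio at least $\frac12$, and its double is flat by volume comparison. Thus $B$ is a Euclidean half-space, and the bounded concave function $\ph$ depends only on $D$. Now (\ref{modica}) reads $\mathcal L\sqrt q=0$. Lemma \ref{liouville}(b) gives $q\equiv1$, that is, $s=D$.

The function $v=u-t-\lambda(x)$ therefore solves the heat equation. By (A2), $dx$ converges exponentially to a constant isometry as $D\to\infty$. Since the image contains the half-space above, this isometry sends $\nabla D$ to $-\omega$. Hence $|\nabla v|\le Ce^{-cs}$, and Lemma \ref{liouville}(a) applied to $|\nabla v|^2$ shows that $v$ is constant. Letting $D\to\infty$ in (\ref{Dlow}) gives $v\le0$. This contradicts $u\ge\lambda+\eps$.
\end{proof}

Combining the two speed bounds, we get

\begin{prop}\label{measure}
The measure $\mu$ of an eternal $\Lambda$-admissible flow is nonzero, and
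\begin{align}\label{bD}
-D-C\le b_\mu(x,t)\le C-cD,\qquad\{b_\mu(\cdot,t)\le-C\}\subset x(M,t).
\end{align}
If eternal $\Lambda$-admissible flows converge, together with their maps $x$, to an admissible flow, then their measures converge weakly to its measure.
\end{prop}

\begin{proof}
Placing the origin at any point of $x(M,t)\times\{t\}$, we get $b_\mu(x,t)\le C$ from Proposition \ref{monotone}. By Lemma \ref{speed}, $x(p,\cdot)$ moves a bounded distance during $[t,t+cD(p,t)]$. Since $\partial_tb_\mu=1$, this gives the upper bound in (\ref{bD}).

Let $\tau_0$ correspond to the mass bound $1$ in Lemma \ref{initial}, and let $y\in x(N,t)$. Place the origin at $(y,t+\tau_0)$. If $b_\mu(y,t+\tau_0)\le0$, then Lemma \ref{barrier} says that $y\notin x(N,t)$, which is absurd. So $b_\mu\ge-\tau_0$ on the axis. This shows that $\mu\ne0$. It also gives the lower bound, because $b_\mu(x,t)$ is $1$-Lipschitz. Points mapped into the convex set $\{b_\mu\le-C\}$ thus have large depth. So $x(M,t)$ meets this set in a nonempty open and closed subset, and (\ref{bD}) is proved.

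In (\ref{upper}), let $T\to\infty$ and then $\eps\to0$. Integrating over $\Sp$, we obtain
\begin{align}\label{mass}
\mu_\tau(\Sp)\le(1+C\tau^{-1/2})\big(\mu(\Sp)+C\tau^{-1}\big).
\end{align}
For smooth $\zeta$ with $1\le\zeta\le2$, apply Proposition \ref{monotone} to $\zeta$ and $3-\zeta$. With (\ref{mass}) this gives
$$|\mu_\tau(\zeta)-\mu(\zeta)|\le C(\zeta,n,\Lambda,A)\,\tau^{-1/5}.$$
For fixed large $\tau$, the measure $\mu_\tau$ is determined by a compact part of the flow, and it converges along a convergent sequence of flows. The last assertion follows.
\end{proof}

By (\ref{bD}) and (A3), $b_\mu$ decreases linearly in the direction $e$. So $\omega\cdot e\le-c$ on $\supp\mu$, and the cone $\mathcal C_{\supp\mu}$ has nonempty interior.

\section{Uniqueness}

In this section we prove

\begin{theo}\label{unique}
Let $(M_j,g_j(t),x_j)$, $j=1,2$, be eternal admissible flows with the same measure $\mu$. There is an equivariant diffeomorphism $F$ with $F^*g_2(t)=g_1(t)$ and $x_2\circ F=x_1$ for all $t$.
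\end{theo}

Write $b=b_\mu$. It is convex, with $\partial_tb=1$, $|\nabla b|\le1$ and $\Delta b\le\frac12$. For $a\ge0$, let $M_1^a$ be the delayed flow $(g_1(t-a),x_1(t-a))$. We keep the notation $g_1,x_1,D_1$ for it. Its measure is $e^{-a/2}\mu$. For a map $F:M_1^a\to M_2$, put
$$\beta_1=b(x_1,t),\qquad\beta_2=b(x_2\circ F,t),\qquad Y=x_2\circ F-x_1,\qquad\eta=|dF|^2-1,$$
where $|dF|$ is the operator norm. By (\ref{bD}),
\begin{align}\label{beta1}
-D_1-C\le\beta_1-a\le C-cD_1.
\end{align}
We now let $\alpha\le\frac14$ be a new positive constant, small in terms of $n$ and $\Lambda$. Since $\Box\beta_1\ge\frac12$,
\begin{align}\label{weight}
\Box e^{\alpha\beta_1}\ge\frac\alpha4e^{\alpha\beta_1}.
\end{align}

By a \textit{flow map} we mean an $O(2)$-equivariant solution $F:M_1^a\to M_2$ of the harmonic map heat flow with bounded differential. Both flows have bounded geometry. So a flow map exists for a short time from any equivariant Lipschitz map, continues while $|dF|$ stays bounded, and satisfies uniform interior estimates.

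Let $\lambda_j$ be the singular values of $dF$, and let $e_j$ be the corresponding frame of $M_2$. Then $\Box Y=\sum_j(1-\lambda_j^2)\nabla^2x_2(e_j,e_j)$. As long as $\eta\le\frac12$, (A2) and (\ref{bD}) give
\begin{align}\label{boxY}
|\Box Y|\le C\min(1,e^{c\beta_2}),\qquad\Box\beta_2\ge\tfrac14-Ce^{c\beta_2}.
\end{align}
In an evolving orthonormal frame, the Bochner formula for $h=g_1-F^*g_2$ is (cf. \cite{LT})
\begin{align}\label{bochner}
(\Box h)(v,v)=2|\nabla dF(\cdot,v)|^2+2\sum_j(1-\lambda_j^2)\Rm_2(dFv,e_j,e_j,dFv).
\end{align}
If $v$ is a unit vector with $|dFv|=|dF|$, it follows in the barrier sense that
\begin{align}\label{boxeta}
\Box\eta\le2\eta\,\Ric_2(dFv,dFv).
\end{align}
We say that $F$ is \textit{$A$-controlled} at a given time if
$$|Y|\le Ae^{\alpha\beta_1}\quad{\rm on}\ M_1,\qquad\beta_2\ge-A\quad{\rm on}\ \{\beta_1\ge0\}.$$

\begin{lem}\label{control}
There is $A_0=A_0(n,\Lambda)$ with the following property. A flow map with $\eta\le\frac12$ which is $A$-controlled at time $t_0$ is $A(t)$-controlled at each later time $t$, where $A(t)=\max(A_0,A-(t-t_0)/8)$.
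\end{lem}

\begin{proof}
By (\ref{boxY}), $\Box|Y|\le C_1\min(1,e^{c(\beta_1+|Y|)})$. If $\alpha A_0\ge1$, the function $V=A(t)e^{\alpha\beta_1}$ satisfies $\Box V\ge\alpha V/8$. Where $V\ge8C_1/\alpha$, this is at least $C_1$. Elsewhere
$$C_1\min(1,e^{c(\beta_1+V)})\le Ce^{\alpha\beta_1}\le\alpha V/8,$$
provided $A_0$ is large. So $|Y|\le V$ by comparison. In particular $\beta_2\ge-A(t)$ on $\{\beta_1=0\}$. The second inequality in (\ref{boxY}) extends this bound to $\{\beta_1\ge0\}$.
\end{proof}

The continuity of the measure enters in the next lemma.

\begin{lem}\label{notouch}
Given $a_0,A,\delta>0$, there is $\eps_0\in(0,\frac12)$ such that the following holds. Let $a\ge a_0$, and let $F$ be an $A$-controlled flow map on $[t-\eps_0^{-1},t]$ with $\eta\le\eps_0$. Then at time $t$, every unit vector $v$ with $|dFv|\ge1$ satisfies $\Ric_2(dFv,dFv)\le\delta$.
\end{lem}

\begin{proof}
Take counterexamples $(a_i,F_i,p_i,v_i)$ with $\eps_0\to0$, and shift their final times to $0$. The points $F_i(p_i)$ have bounded depth by (A2). In the limit we get an ancient $1$-Lipschitz harmonic map heat flow $F:M'\to M''$. Here $M''$ is admissible, and $M'$ is admissible or flat. At time $0$ there is a vector $v\in\ker h$ with $\Ric(dFv,dFv)\ge\delta$.

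Both terms on the right of (\ref{bochner}) are now nonnegative. By the strong maximum principle \cite[Lemma 8.2]{Ha}, $\ker h$ is a parallel distribution at time $0$, and both terms vanish on it. So $F$ maps the leaves isometrically and totally geodesically, and the Ricci curvature of the leaf in the direction $v$ equals $\Ric(dFv,dFv)>0$. Hence $M'$ is not flat. It is admissible, and it splits invariantly as $L\times L'$ with $TL=\ker h$. By Lemma \ref{geometry}(d), $\partial_\theta$ is tangent to $L$. Equivariance then gives $s\circ F=s$.

In particular the depth is unbounded on $F(M')$. If $\beta_1(p_i)\to\infty$ along a subsequence, the second control condition and (\ref{bD}) would bound it. So $\beta_1(p_i)$ is bounded above. By (\ref{beta1}) we may assume that $a_i\to a\in[a_0,\infty)$. Subtract $x_1(p_i)$ from both $x_1$ and $x_2$. They converge to maps $x',x''$ with
$$|x''\circ F-x'|\le C'e^{-cs}.$$
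By interpolation, $h\to0$ on horizontal vectors as $s\to\infty$. But $h$ is parallel along $L$, and $s$ is unbounded on $L$. Hence $h=0$ at time $0$, and also at all earlier times by the strong maximum principle.

Thus $F$ is a time-independent isometry, and $x''\circ F=x'$ by Lemma \ref{liouville}(a). So $M'$ and $M''$ have the same measure. By Proposition \ref{measure}, their measures are nonzero and differ by the factor $e^{-a/2}\neq1$. This is a contradiction.
\end{proof}

Let $\mathcal I$ be the set of $a\ge0$ for which there is an eternal $1$-Lipschitz flow map $M_1^a\to M_2$ that is $A_0$-controlled at all times. By compactness, $\mathcal I$ is closed.

\begin{lem}\label{improve}
Given $a_0>0$ and $A\ge A_0$, there is $\eps>0$ with the following property. Let $a\ge a_0$. Suppose that at each time $t_0$ there is an equivariant $A$-controlled Lipschitz map $M_1^a\to M_2$ with $\eta\le\eps e^{\alpha(\beta_1-a)}$. Then $a\in\mathcal I$.
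\end{lem}

\begin{proof}
Take $\eps_0$ from Lemma \ref{notouch} with $\delta=\alpha/16$, and run the flow from $t_0$. As long as $\eta\le\eps_0$, the map stays $A$-controlled by Lemma \ref{control}. Where $\eta>0$, (\ref{boxeta}) gives $\Box\eta\le C\eta$. After time $t_0+\eps_0^{-1}$, Lemma \ref{notouch} improves this to $\Box\eta\le\alpha\eta/8$. So by (\ref{weight}),
$$\eta\le\eps\,e^{C/\eps_0}e^{-\alpha(t-t_0)/8}e^{\alpha(\beta_1-a)}.$$
(On the initial interval, apply the maximum principle to mollifications of the initial map and pass to the limit.) Since $\beta_1-a\le C$, a small $\eps$ keeps $\eta<\eps_0$ for all time. Now let $t_0\to-\infty$. The limit is $1$-Lipschitz, and it is $A_0$-controlled by Lemma \ref{control}.
\end{proof}

\begin{lem}\label{slide}
$0\in\mathcal I$.
\end{lem}

\begin{proof}
We first show that all large $a$ belong to $\mathcal I$. Fix $t_0$ and put $t_1=t_0-a$. For a small $\kappa=\kappa(n,\Lambda)>0$, let $\pi$ be the nearest point projection onto the convex set $E=\{b(\cdot,t_1)\le-\kappa a\}$. By (\ref{bD}), we may define on the orbit spaces
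$$F_1=x_2(\cdot,t_1)^{-1}\circ\pi\circ x_1,$$
where $x_1$ is the map of $M_1^a$ at time $t_0$. Note that $b(x_1,t_1)=\beta_1-a$.

Points of $M_2$ over $\partial E$ have depth at most $C\kappa a$ at time $t_1$. Since $\partial_tD\le-c\min(D,1)$ and $\kappa$ is small, at time $t_0$ their depth is at most $\eps_a=e^{-ca}$. Let $r_0=r_0(n,\Lambda)$ be smaller than the normal injectivity radius of the axis. At time $t_0$, let $Q$ move points along normal geodesics by
$$r\mapsto\frac{r_0(r-\eps_a)_+}{r_0-\eps_a},\qquad r\le r_0,$$
and fix all deeper points. Then $|dQ|\le1+C\eps_a$. The map $F_0=Q\circ F_1$ sends $\{x_1\notin E\}$ into the axis, so it lifts to an equivariant Lipschitz map $M_1\to M_2$.

By Lemma \ref{speed} and (\ref{bD}), $Q$ has an effect only where $\beta_1\ge-Ca$. We also have $g_2(t_0)\le g_2(t_1)$. The angular stretch of $F_0$ is at most $2/\ph_1$ on $\{x_1\in E\}$ and is zero elsewhere. Therefore, as $\alpha$ is small,
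$$\eta\le Ce^{c\min(\beta_1-a,-\kappa a)}+C\eps_a\mathbf 1_{\{\beta_1\ge-Ca\}}\le Ce^{-ca}e^{\alpha(\beta_1-a)}.$$

Next we check that $F_0$ is $A$-controlled with $A$ independent of $a$. If $x_1(p)\notin E$, then $\beta_1\ge(1-\kappa)a$, $|Y|\le Ca$ and $\beta_2\ge-C$, which suffices. If $y=x_1(p)\in E$, put $Y_1(t)=x_2(F_1(p),t)-y$. Then
$$Y_1(t_1)=0,\qquad|Y_1'|\le C\min\big(1,e^{c(b(y,t)+|Y_1|)}\big).$$
As in Lemma \ref{control}, this gives $|Y_1|\le Ce^{\alpha b(y,t)}$. The map $Q$ adds at most $\eps_a\mathbf 1_{\{\beta_1\ge-Ca\}}\le e^{\alpha\beta_1}$. Suppose moreover that $\beta_1\ge0$. At the time when $b(y,t)=0$, the point $F_1(p)$ has depth at most $C$ by (\ref{bD}). Depth decreases in time, so $\beta_2\ge-C$ at $t_0$. Lemma \ref{improve} now shows that $a\in\mathcal I$ for large $a$.

Finally let $0<a\in\mathcal I$, with flow map $F$, and let $a'<a$ be close to $a$. By (A2), replacing $a$ by $a'$ changes $g_1$ and $x_1$ by at most $C(a-a')e^{-cD_1}$. By (\ref{beta1}), each $F(\cdot,t_0)$ is then a $C$-controlled map $M_1^{a'}\to M_2$ with $\eta\le C(a-a')e^{\alpha(\beta_1-a')}$. So $a'\in\mathcal I$ by Lemma \ref{improve}. Since $\mathcal I$ is closed, its minimum is $0$.
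\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Lemma \ref{slide} gives $1$-Lipschitz flow maps $F:M_1\to M_2$ and $F':M_2\to M_1$. At a fixed time, $P=F'\circ F$ is an equivariant $1$-Lipschitz map with $|x_1\circ P-x_1|\le Ce^{-cD}$. It is proper, and at large depth it is $C^1$-close to the identity on $B$. So it has degree one modulo $2$, and it is surjective.

Let $\xi$ be a unit vector in the interior of $\mathcal C=\mathcal C_{\supp\mu}$. For large $r$, the point $y_r=x_1^{-1}(r\xi)\in B$ has depth at least $c_\xi r$. Define
$$h_\xi(p)=\limsup_{r\to\infty}\big(r-\dist_B(p,y_r)\big).$$
This is a finite $1$-Lipschitz function. Since $\dist_B(Py_r,y_r)\to0$, we have $h_\xi\circ P\ge h_\xi$.

Every point $p$ lies within bounded distance of $\{b\le-C\}$. Along the segment from there to $r\xi$, the depth grows linearly, by the convexity of $b$. So (A2) gives $h_\xi\ge\xi\cdot x_1-C_\xi$. Choose finitely many $\xi$ with $\max_\xi\xi\cdot y>0$ on $\mathcal C\setminus\{0\}$. The image of $x_1$ lies in $\{b\le C\}$, whose recession cone is $\mathcal C$. Hence the sublevel sets $U$ of $\max_\xi h_\xi$ are compact, and $P^{-1}(U)\subset U$. By surjectivity,
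$${\rm Vol}(U)\le\int_{P^{-1}(U)}|\det dP|\le\int_U|\det dP|\le{\rm Vol}(U).$$
So $|\det dP|\equiv1$, and $F$ is a local isometry. Since $M_2$ is simply connected, $F$ is an isometry. It is thus harmonic, hence independent of time. Lemma \ref{liouville}(a) gives $x_2\circ F=x_1$.
\end{proof}

\section{Existence}

\begin{prop}\label{exist}
Let $\mu\ne0$ be a finite measure with $\supp\mu\subset\{\omega\cdot e\le-\kappa\}$ for some $\kappa>0$. Then $\mu$ is the measure of an eternal admissible flow.
\end{prop}

We obtain the flow as a limit of flows starting from convex hypersurfaces. In this section the constants depend on $\mu$, but not on $T$.

The cigar $ds^2+4\tanh^2(s/2)d\theta^2$ is the graph of a smooth convex radial function $H$ on the disc $\{z\in\R^2:|z|<2\}$. Here $\ph=|z|$ and $dH/du=-\sqrt{1+w}$. We choose the additive constant so that $H+u\to0$ as $|z|\to2$. Then $u\le-H\le u+w$. With $b=b_\mu(\cdot,-T)$, let
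$$\Sigma_T=\{(y,z)\in\R^d\times\R^2\,|\ b(y)+H(z)=0\}.$$
This is a complete convex $O(2)$-symmetric hypersurface, so $\Rm\ge0$. On it,
\begin{align}\label{ub}
u\le b\le u+w.
\end{align}
Let $g(t)$ be the Ricci flow starting from $\Sigma_T$ at time $-T$ \cite{Sh}. It keeps $\Rm\ge0$, and it keeps the symmetry by uniqueness \cite{ChZ}. Let $x$ solve the heat equation with initial value $y$. It stays $1$-Lipschitz.

\begin{lem}\label{approx}
This flow exists for all $t\ge-T$ and is $\Lambda$-admissible, with $\Lambda$ independent of $T$.
\end{lem}

\begin{proof}
\textit{The initial metric.} We have $-\partial_eb\ge\kappa$ and $|\nabla b|\le1$, and all higher derivatives of $b$ are bounded. So $\Sigma_T$ has uniformly bounded geometry, and its orbit space has uniformly Euclidean volume growth. From $\bar g=|dy|^2+d\ph^2$ and $ds^2=db^2+d\ph^2$ we get
\begin{align}\label{sinit}
|\nabla b|\le|\nabla s|\le1,\qquad d-\tr G=|\nabla\ph|^2\le w^2.
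\end{align}
Write $\asymp$ for comparability up to constants. The normal vector $(\nabla b,\nabla H)$ has length $\asymp w^{-1}$. Also $H'(\ph)/\ph\asymp w^{-1}$ and $H''(\ph)\asymp w^{-2}$. Hence the second fundamental form ${\rm II}$ has eigenvalue $\kappa_\theta\asymp1$ in the direction $e_\theta$, and its horizontal part satisfies $cw\,ds^2\le\overline{\rm II}\le Cw\,\bar g$.

By the Gauss equation, $R_\theta\asymp w$, and the horizontal part of $\Ric$ is at most $C\,\overline{\rm II}$. Moreover $|\nabla^2x|\le Cw$ and $\nabla^2(e\cdot x)\asymp w\,{\rm II}$. The Hessian of $w$ has horizontal part $\frac12(\ph^2\kappa_\theta\overline{\rm II}-w^2ds^2)$ and vertical part $-\frac12|\nabla\ph|^2$. So we can choose $A_2$ large, and then $A_1/A_2$ large, such that
$$f=A_1e\cdot x+A_2w\qquad{\rm satisfies}\qquad\nabla^2f\ge\Ric\quad{\rm at}\ t=-T.$$

\textit{The curvature bound.} Extend $f$ by the heat equation. Both $\nabla^2f$ and $\Ric$ solve the Lichnerowicz heat equation. This equation preserves nonnegativity when the sectional curvature is nonnegative. So $0\le\Ric\le\nabla^2f$ persists, and
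$$\Box(R+|\nabla f|^2)=2|\Ric|^2-2|\nabla^2f|^2\le0.$$
The flow therefore exists for all time, with uniform bounds on $\Rm$, $\nabla f$, $\nabla x$ and their derivatives. Distances change by at most $C(t+T)$ \cite[8.3]{Pe}. So the asymptotic cone of $B$, and hence its asymptotic volume ratio, does not change. As in Section 3, the geometry is uniformly bounded.

\textit{Condition (A1).} We have $|\nabla\ph|=|\nabla\partial_\theta|/\sqrt2$, so $\Box|\nabla\ph|\le C|\nabla\ph|$. Since $\Box w\ge0$, it follows that $q$ is bounded on finite time intervals. Then (\ref{modica}) and (\ref{sinit}) give $q\le1$.

The proof of (\ref{rthetapos}) applies here, as $R_\theta\asymp w$ initially. Let $\delta$ be as in Section 3. By (\ref{rtheta}), we get $w\le CR_\theta$ on $\{D\ge\delta\}$. On this set,
\begin{align}\label{fs}
\langle\nabla f,\nabla s\rangle=\frac\ph w\nabla^2f(e_\theta,e_\theta)\ge\frac\ph wR_\theta\ge c.
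\end{align}
Thus $|\nabla s|\ge c$ everywhere.

\textit{Conditions (A2) and (A3).} Consider a limit of these flows based at points where $s\to\infty$. Up to the base time, it is the product of a circle and a flow with Euclidean volume growth. Either it is ancient, and so flat by (P), or it starts from a flat metric and stays flat. Hence $R\to0$ uniformly as $s\to\infty$.

Both $v=R$ and $v=|\nabla^2x|$ satisfy $\Box v\le CRv$, and $v\le Cw$ initially. Using (\ref{walpha}) on a region $\{s\ge s_1\}$ where $R$ is small, we get $v\le Cw^{1/2}$. Then $\Box(d-\tr G)=2|\nabla^2x|^2$ gives $|G-I|\le d-\tr G\le Cw^{1/2}$. This is (A2). Finally, $0\le f-A_1e\cdot x\le A_2w$ by the maximum principle. So (A3) follows from (\ref{fs}) by interpolation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
Let $\mu^T_\tau$ denote the measure (\ref{mutau}) of the flow starting from $\Sigma_T$. Apply Lemma \ref{barrier} with $b_0=b$, so that $W^T=e^{b_\mu/2}$. Condition (\ref{H1}) holds for a fixed $\tau_0$. Condition (\ref{H2}) holds for every $\eps>0$, because $u\le b\le\hat b\le\hat\rho$ initially. We conclude that $\dist(0,x(M,0))\le C$, and that (\ref{mass}) holds with $\mu^T_\tau$ on the left.

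Next we bound $\mu^T_T$ from below. Let $K=K(T)$ and suppose that $b(T\omega)\ge-K/2$. Since $b(0)=-T+O(1)$, convexity gives $|\nabla b|\ge1-CK/T$ within distance $O(K)$ of $T\omega$. Let $p$ satisfy $|x(p)-T\omega|\le2K$ and $D(p)\ge K+\log4$. Following the gradient line of $s$ from $p$ to $N$ and using (\ref{sinit}), we get $s(p)\ge D(p)-o(1)$. So $b(x(p))\le-K+o(1)$ by (\ref{ub}). As $b$ is $1$-Lipschitz, (\ref{hull}) gives $\rho_T(T\omega)\ge b(T\omega)-o(1)$. Hence, for smooth $\zeta>0$,
$$\liminf_{T\to\infty}\mu^T_T(\zeta)\ge\lim_{T\to\infty}\Big(\frac T{4\pi}\Big)^{\frac{d-1}2}\iint\zeta(\omega)e^{-T|\omega-\omega'|^2/4}d\omega\,d\mu(\omega')=\mu(\zeta).$$
By Proposition \ref{monotone},
\begin{align}\label{lowermu}
\liminf_{T\to\infty}\mu^T_\tau(\zeta)\ge\mu(\zeta)-C_\zeta\tau^{-1/5}.
\end{align}

Base the flows at time $0$ at points where $x$ is bounded. These points have bounded depth, since otherwise $\mu^T_\tau$ would be negligible along a subsequence, contrary to (\ref{lowermu}). So a subsequence converges to an eternal admissible flow. Its measure is at least $\mu$ by (\ref{lowermu}), and has mass at most $\mu(\Sp)$ by (\ref{mass}). It therefore equals $\mu$.
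\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to identify the solitons among the eternal admissible flows.

\begin{lem}\label{steady}
The measure of a flying wing belongs to $\mathcal M$. Conversely, an eternal admissible flow with measure in $\mathcal M$ is the flow of a flying wing.
\end{lem}

\begin{proof}
The flow $(g(t+h),x(\cdot,t+h)-hv)$ has measure $e^{h(1+\omega\cdot v)/2}\mu$. For a wing, (\ref{selfsim}) says that this equals $\mu$. So $\supp\mu\subset\{\omega\cdot v=-1\}$.

Conversely, assume this inclusion. By Theorem \ref{unique} there are diffeomorphisms $\Psi_h$ satisfying $\Psi_h^*g(t)=g(t+h)$ and (\ref{selfsim}). We may choose them to preserve $\theta$. Taking $t$ very negative in (\ref{selfsim}), we see that $\Psi_h$ is smooth in $h$ on $M\setminus N$. The field $X=-\partial_h\Psi_h|_{h=0}$ is independent of $t$, and
$$L_Xg=2\Ric,\qquad dx(X)=v-\Delta x.$$
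The first equation gives $\nabla^2X=\Rm*X+\nabla\Ric*g$, which is a linear ODE for $(X,\nabla X)$ along curves. So $X$ and its derivatives are bounded up to the axis, and $X$ extends smoothly to $M$. Taking the divergence of the same equation gives $\Delta X+\Ric(X)=0$.

Put $f=v\cdot x$. Both $X$ and $\nabla f$ solve $\partial_tV=\Delta V+\Ric(V)$. Hence $\Box|X-\nabla f|^2\le0$. Also $|X-\nabla f|\le Ce^{-cs}$ by (A2). Lemma \ref{liouville}(a) gives $X=\nabla f$, that is, $\Ric=\nabla^2f$. The metric is not flat by (\ref{ricint}), and $B$ has Euclidean volume growth by Lemma \ref{geometry}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\mu\in\mathcal M$, let $M_\mu$ be the time zero slice of the eternal admissible flow with measure $\mu$. It exists by Proposition \ref{exist}, is unique by Theorem \ref{unique}, and is a flying wing by Lemma \ref{steady}. Every flying wing arises in this way, by Proposition \ref{wingadm} and Lemma \ref{steady}. A Euclidean motion of $x$ replaces $\mu$ by an equivalent measure, and all equivalent measures arise in this way.

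For injectivity, suppose that $(M,g)$ carries two flying wing structures. The two potentials differ by a function with parallel gradient, so they generate the same Ricci flow. The axis is determined by this flow: it is the set of points whose pointed limits as $t\to-\infty$ are not flat. The generator of the second circle action is a bounded periodic Killing field on the limit $\R^d\times\Sp^1$ of $M\setminus N$. So it is $\pm\partial_\theta$. Thus $B$ and $\ph$ are the same for both structures. By Remark \ref{xunique}, the two measures are equivalent.

Part (i) follows from Lemma \ref{geometry}, (\ref{bD}) and $|\nabla b_\mu|\ge c$. For large $z$, the convex set $\{b_\mu(\cdot,0)\le-z\}$ has finite Hausdorff distance from $x(M,0)$, and $x^{-1}$ is $(1+Ce^{-cz})$-Lipschitz on it. So the asymptotic cone of $M_\mu$ is the recession cone $\mathcal C_S$ of this set. This is (ii).

If $S$ does not span $\R^d$, then $\mathcal C_S$ contains a line, and $M_\mu$ splits off a line by Toponogov's theorem. If $S$ spans $\R^d$, then $M_\mu$ has no Euclidean factor, so it is irreducible by Lemma \ref{geometry}(d). It is not Einstein, by (A2). By Berger's classification its holonomy is $SO(n)$ or $U(n/2)$. In the second case every isometry would be holomorphic or antiholomorphic. This is impossible for the reflection $\theta\mapsto-\theta$, which fixes a hypersurface, since $n>2$. By the strong maximum principle \cite[Section 8]{Ha}, the image of $\Rm$ is the holonomy algebra $\mathfrak{so}(n)$. Hence $\Rm>0$.
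\end{proof}

\begin{proof}[Proof of Corollaries \ref{moduli} and \ref{three}]
The set $S$ lies on a sphere in an affine hyperplane that misses $0$. So each of its points spans an extreme ray of the cone dual to $\mathcal C_S$. Thus the isometry class of $\mathcal C_S$ determines $S$ up to $O(d)$. The wings with this cone correspond to the measures with support $S$, modulo the symmetries of $S$ and multiplication by $e^{a\cdot\omega}$. For finite $S$, the logarithms of the weights form a copy of $\R^m$, in which the functions $a\cdot\omega$ form a $k$-dimensional subspace. For infinite $S$, an infinite-dimensional space of densities is divided by a finite-dimensional group. This proves Corollary \ref{moduli}.

A 3-dimensional steady soliton has nonnegative curvature \cite{Ch}. If it is neither flat nor positively curved, it is a quotient of $\R\times{\rm cigar}$. If it is positively curved and is not the Bryant soliton, then by \cite{L2} it is $O(2)$-symmetric and asymptotic to a sector with angle in $(0,\pi)$. The limiting circle action on the sector is trivial, so $B$ has the same asymptotic cone. The soliton is therefore a flying wing in the sense of Definition \ref{wing}. The sector is $\mathcal C_S$ for a pair $S$ of independent vectors, and Corollary \ref{three} follows from Corollary \ref{moduli}.
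\end{proof}

\end{document}
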